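# Global Strichartz estimates without asymptotics at infinity, and a sharp curvature threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove all global-in-time Strichartz estimates for the Schrödinger equation, including the inhomogeneous double endpoint, on nontrapping manifolds of dimension $n\ge2$ whose metric need not converge to any model at infinity. Besides scale-invariant bounds, we assume only that a distance function is sufficiently convex. In particular, the estimates hold on simply connected manifolds with these bounds and radial curvature at most $\kappa/t^2$, where $\kappa<1/4$. For every $\kappa>1/4$ and $n\ge3$ we give a nontrapping counterexample.

## 1. Results

A pair $(q,p)$ is *admissible* if $2\le q\le\infty$, $2\le p<\infty$ and $2/q+n/p=n/2$. For solutions of $(\partial_t+iP)u=F$ we study the estimate

$$\|u\|_{L^q(\mathbb R;L^p)}\le C\big(\|u(0)\|_{L^2}+\|F\|_{L^{\tilde q'}(\mathbb R;L^{\tilde p'})}\big)\tag{1.1}$$

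for admissible pairs $(q,p)$ and $(\tilde q,\tilde p)$.

### Previous results

- Hassell and Zhang [HZ] proved (1.1) for all pairs on nontrapping scattering manifolds with $n\ge3$, allowing potentials of size $O(r^{-3})$. Zhang and Zheng [ZZ] treated inverse-square potentials and mild trapping for the same metrics.
- Bouclet and Mizutani [BM] allowed metrics converging to a cone at any polynomial rate. For nontrapping metrics and $n\ge3$ they obtained (1.1), apart from the inhomogeneous double endpoint. They also treated mild trapping.
- On $\mathbb R^n$, Tataru [Ta] and Marzuola, Metcalfe and Tataru [MMT] treated $C^2$ metrics whose scale-invariant $C^2$ distances to the flat metric are summable over dyadic annuli.
- On asymptotically conic surfaces, Z. Zhang [Zh] recently obtained lossless estimates on unit time intervals, allowing negatively curved trapping.

All these results require the metric to converge at infinity. Without convergence, the best general result I know is Mizutani's [Mi]. For nontrapping metrics on $\mathbb R^n$ with symbol bounds and a convex function near infinity, it gives estimates that are local in time and lose $\varepsilon$ derivatives.

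### New results

Let $(M,g)$ be complete, connected and without boundary, of dimension $n\ge2$. Fix $o\in M$ and put $\langle x\rangle=1+\operatorname{dist}(o,x)$. For a smooth $w>0$ let

$$d\mu=w\,d\mathrm{vol},\qquad \Delta_w=w^{-1}\operatorname{div}(w\nabla),\qquad P=-\Delta_w .$$

The main case is $w=1$. The weight lets us include divergence-form operators and potentials. We assume:

**(H1)** For all $k\ge0$, $|\nabla^k\mathrm{Rm}|\le C_k\langle x\rangle^{-2-k}$ and $|\nabla^k\log w|\le C_k\langle x\rangle^{-k}$. Also $\operatorname{inj}(x)\gtrsim\langle x\rangle$ and $\operatorname{vol}B(o,R)\lesssim R^n$.

**(H2)** Outside a compact set, $M=(\rho_0,\infty)\times Y$ with $Y$ closed, possibly disconnected, and $g=d\rho^2+h_\rho$. Moreover, for some $c_0>1/2$,
$$\operatorname{Hess}\rho\ge \frac{c_0}{\rho}\,h_\rho .$$

**(H3)** Every geodesic tends to infinity in both directions.

Convexity conditions of type (H2) come from the scattering theory of Ito and Skibsted [IS].

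**Theorem 1.** *Under (H1)–(H3), estimate (1.1) holds for all admissible pairs, including $q=\tilde q=2$ when $n\ge3$.*

For example, (H1) and (H2) hold for ends $d\rho^2+\rho^2\gamma(\log\rho)$, where $\gamma$ is a uniformly positive family of metrics on $Y$, bounded with all derivatives, and $\gamma'\ge-(1-\varepsilon)\gamma$. The cross-section may oscillate forever with large amplitude.

**Corollary 2.** *Estimate (1.1) holds for all admissible pairs in each of the following cases.*

*(a) $P=-\Delta_g$, where $g$ is nontrapping and $|\nabla_{g_0}^k(g-g_0)|\le C_kr_0^{-k}$ near infinity for all $k$. Here $g_0=dr_0^2+r_0^2h$ is a cone over a closed manifold, and $C_0,C_1,C_2\le\varepsilon(g_0)$. No decay of $g-g_0$ is required.*

*(b) $P=-\Delta_g$, where $M$ is simply connected and satisfies (H1), and for some $\kappa<1/4$,*
$$\sec(\dot\gamma(t),\cdot)\le\kappa/t^2\quad\text{along every unit speed geodesic with }\gamma(0)=o.\tag{1.2}$$

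*(c) $P$ is replaced by $-\Delta_g+V$, where $n\ge3$, (H1)–(H3) hold, $V$ is real, and $|\nabla^kV|\le C_k\langle x\rangle^{-2-\varepsilon-k}$. We assume that $-\Delta_g+V\ge0$ and that this operator annihilates no nonzero function tending to $0$ at infinity.*

Part (c) contains Theorems 1.1 and 1.2 of [HZ]. Part (a) contains the nontrapping theorem of [BM], and adds dimension two and the double endpoint. For smooth time-independent metrics, it also replaces the summability in [Ta, MMT] by smallness of the supremum near infinity.

The constant $1/4$ in (b) is sharp.

**Theorem 3.** *Let $n\ge3$ and $\kappa>1/4$. There is a nontrapping metric on $\mathbb R^n$ satisfying (H1) and (1.2), for which $|x|^2$ is uniformly convex, such that $e^{it\Delta_g}$ is unbounded from $L^2$ to $L^2([-1,1];L^{2n/(n-2)})$.*

Thus the loss in [Mi] cannot in general be removed at the endpoint. We do not treat the case $\kappa=1/4$, trapping, $C^2$ coefficients, or general inverse-square potentials.

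The proof combines local smoothing with an outgoing parametrix, as in [ST, Ta]. The new difficulty is that outgoing waves may decay more slowly than $t^{-n/2}$. We show that distant dyadic annuli nevertheless interact weakly. At the endpoint this uses refined decoupling for the parabola along each ray.

## 2. Preliminaries

Decreasing $c_0$ if necessary, fix $1/2<c<c_1<c_0<1$. The geodesics $\rho\mapsto(\rho,\omega)$ are called *rays*. The Riccati equation along rays gives $|\operatorname{Hess}\rho|\lesssim1/\rho$.

Higher derivatives of $\rho$ need not satisfy symbol bounds, so we also use a smoothed version. Take a partition of unity subordinate to normal charts of radius comparable to $\rho$. In each chart, mollify $\rho$ at a much smaller scale proportional to $\rho$, and patch the results. Since $\rho\operatorname{Hess}\rho$ is bounded, for any $\epsilon_1>0$ this gives a smooth function $r\ge0$ on $M$ and $R_0\ge1$ such that, on $\{r\ge R_0\}$,

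$$r\asymp\rho,\quad|\nabla^kr|\lesssim r^{1-k},\quad|\nabla r-\nabla\rho|\le\epsilon_1,\quad r\operatorname{Hess}r\ge c_0(g-dr^2)-\epsilon_1g.\tag{2.1}$$

We take $\epsilon_1$ small. In particular, $\operatorname{Hess}(r^2/2)\ge g/2$ there.

### Reduction to one frequency

Integrating $|f|\Delta\rho$ by parts on the end, and using Poincaré's inequality on a connected compact domain, gives $\|f/\langle x\rangle\|_1\lesssim\|\nabla f\|_1$ for $f\in C_c^\infty$. Summing local Sobolev inequalities on balls of radius comparable to $\langle x\rangle$ then gives $\|f\|_{n/(n-1)}\lesssim\|\nabla f\|_1$.

Together with (H1), this implies $\mu(B(x,R))\asymp R^n$ and Gaussian upper bounds for $e^{-tP}$ [Da]. Hence the Littlewood–Paley square function inequality for $P$ holds on $L^p$, $1<p<\infty$ [DOS]. Also, for even Schwartz functions $m$,

$$|m(\sqrt P/\lambda)(x,y)|\le C_N\lambda^n(1+\lambda\operatorname{dist}(x,y))^{-N}.\tag{2.2}$$

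By Minkowski's inequality it suffices to work at one frequency $\lambda\in2^{\mathbb Z}$. **Until the end of Section 7 we replace $g,\rho,r$ by $\lambda^2g,\lambda\rho,\lambda r$, and all constants are independent of $\lambda$.** We leave $\langle x\rangle$ unscaled. Now (2.1) holds for $r\ge\lambda R_0$.

Fix $\psi_0\in C_c^\infty(0,\infty)$ and put

$$U(t)=e^{-itP},\qquad GF(t)=\int_{t'<t}U(t-t')\psi_0(P)F(t')\,dt'.$$

Let $S=L^qL^p$ and $S'=L^{q'}L^{p'}$. We take the endpoint pair if $n\ge3$, and any admissible pair with $q<\infty$ if $n=2$. By duality and interpolation, it suffices to prove

$$\|U(t)\psi_0(P)f\|_S\lesssim\|f\|_2,\qquad\|GF\|_S\lesssim\|F\|_{S'}.\tag{2.3}$$

### Local semiclassical analysis

Put $\Lambda=R_0\max(1,\lambda)$, $\tilde r=\Lambda+r$ and $R_k=2^k\Lambda$ for $k\ge0$. Fix a smooth nondecreasing $\zeta$ with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$.

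On the region $\lambda\langle x\rangle\asymp R$, the metric $R^{-2}g$ has uniformly bounded geometry. An *operator of scale $R$* is a semiclassical pseudodifferential operator for this metric, with $h=1/R$, with kernel supported over this region and a uniformly bounded, compactly microlocalized symbol. An operator is *negligible* if its kernel is $O(\tilde r(x)^{-N}\tilde r(y)^{-N})$ for every $N$. We use the following standard facts [BGT, Zw].

1. Operators of scale $R$ are uniformly bounded $L^a\to L^b$ for $a\le b$. They obey the usual symbolic calculus, and commuting with $P$ gains $R^{-1}$.
2. For $\psi\in C_c^\infty(0,\infty)$, the operator $\psi(P)$ is a sum of operators of scales $R_k$, microsupported in $|\xi|^2\in\operatorname{supp}\psi$, plus a negligible operator. Finite propagation speed and (2.2) reduce this to the local functional calculus. If $\lambda<1$, the part over $r\lesssim1$ is itself negligible by (2.2).
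3. For $B$ of scale $R$ and $|t|\le\eta R$, with $\eta$ small, $U(t)B$ has a compactly supported WKB parametrix with error $O(R^{-\infty})$. Consequently $\|B'U(t)B\|_{L^1\to L^\infty}\lesssim|t|^{-n/2}$ for $B'$ of scale $R$.

If $B$ has scale $R$ and $(\partial_t+iP)v=F_1+F_2$ on $[t_1,t_2]$, it follows that

$$\|Bv\|_S\lesssim\|v(t_1)\|_2+R^{-1/2}\|v\|_{L^2L^2}+\|F_1\|_{S'}+R^{1/2}\|F_2\|_{L^2L^2}.\tag{2.4}$$

Indeed, $Bv$ has forcing $BF_1+BF_2+i[P,B]v$. Divide time into intervals of length comparable to $\eta R$. On each one apply Keel–Tao [KT], starting at a time where $\|v(t)\|_2^2$ is at most its average. Then sum, using $q'\le2\le q$. The term $\|v(t_1)\|_2$ covers the case where the whole interval is shorter.

## 3. Uniform local smoothing

Put $\epsilon_0=c-1/2$ and

$$\|u\|_Z=\|\Lambda^{\epsilon_0}\tilde r^{-1/2-\epsilon_0}u\|_{L^2L^2}.$$

Let $Z'$ be the dual space.

**Proposition 4.** *We have $\|U(t)\psi_0(P)f\|_Z\lesssim\|f\|_2$ and $\|GF\|_{Z\cap L^\infty L^2}\lesssim\|F\|_{Z'}$.*

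For real $f$ let $\mathcal T_f=2\nabla f\cdot\nabla+\Delta_wf$, an antisymmetric operator. Integration by parts gives

$$2\operatorname{Re}\langle Pv,\mathcal T_fv\rangle=4\int\operatorname{Hess}f(\nabla v,\nabla\bar v)-\int(\Delta_w^2f)|v|^2.\tag{3.1}$$

We first exclude positive eigenvalues uniformly, adapting the argument of Froese and Herbst [FH].

**Lemma 5.** *For $E,\lambda_0>0$, we have $\sup_{\lambda\le\lambda_0}\|\tilde r^{-1}\mathbf 1_{[E-\delta,E+\delta]}(P)\|\to0$ as $\delta\to0$.*

*Proof.* Write $X=\nabla(r^2/2)$ and $\mathcal T=\mathcal T_{r^2/2}$. For an increasing function $\phi(r)$, put $m=\phi'/r$ and

$$P_\phi=e^\phi(P-E)e^{-\phi}=P-|\nabla\phi|^2-E+m\mathcal T+(Xm).$$

For real $b$ we have $\operatorname{Re}\langle bv,\mathcal Tv\rangle=-\int(Xb)|v|^2$. Use this and (3.1), and discard the term $\int m|\mathcal Tv|^2\ge0$. For $v$ compactly supported in $\{r\ge a\}$, where $a\ge\lambda R_0$, we obtain

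$$\operatorname{Re}\langle P_\phi v,(\mathcal T-1)v\rangle\ge\int\big(E+|\nabla\phi|^2+X|\nabla\phi|^2-X^2m-Cr^{-2}\big)|v|^2.\tag{3.2}$$

Take $\phi'=\tau r^{-\theta}(1+r/K)^{-2}$ and $\phi(2a)=0$, with $\theta>0$ small. This weight is bounded. By (2.1),

$$X|\nabla\phi|^2\ge-C(\theta+\epsilon_1)\phi'^2-C\tau^2K^{-2\theta}$$

with an absolute constant $C$. Also $|X^2m|\lesssim\phi'/r$. For $\tau\ge\tau_0(a)$ and then $K=K(\tau)$ large, the quantity $r(1+\phi')$ is large throughout $r\ge a$. So the right side of (3.2) is at least $\frac E2\|v\|^2$.

Apply this to $v=e^\phi\zeta(r/a)(1-\zeta(r/b))u$, with $b>3a$. It gives

$$e^{c_a\tau}\|u\|^2_{L^2(3a\le r\le b)}\le C_a\tau\|u\|_{H^1}^2+C_{a,\tau}\Big(\|u\|^2_{H^1(b\le r\le2b)}+b\|(P-E)u\|\,\|u\|_{H^1}\Big).$$

Now let $u_j$ be unit vectors, at frequencies $\lambda_j\le\lambda_0$, whose spectral supports shrink to $E$. It suffices to show that $\|u_j\|_{L^2(r\le R)}\to0$ for each $R$. Among $N$ consecutive dyadic values $b\ge R$, one satisfies $\|u_j\|^2_{H^1(b\le r\le2b)}\lesssim1/N$. Letting $j$, then $N$, then $\tau$ tend to infinity gives

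$$\|u_j\|_{L^2(3a\le r\le R)}\to0,$$

provided $a\ge\lambda_jR_0$ for large $j$.

Passing to a subsequence, there are two cases. If $\lambda_j\to0$, then $a$ is arbitrary, and (2.2) gives $\|u_j\|^2_{L^2(r\le3a)}\lesssim a^n$. If $\lambda_j$ is constant, the $u_j$ are precompact in $L^2_{\rm loc}$. Every limit solves $(P-E)u=0$ and vanishes for $r>3a$, so it is zero by unique continuation. ∎

*Proof of Proposition 4.* We use Mourre's theorem in the following form ([JP], [ABG, Theorem 7.4.1]). Let $H$ be self-adjoint, bounded below and of class $C^2(A)$. Suppose that each point of a compact set $J$ has a neighbourhood $I$ with $\mathbf 1_I(H)[H,iA]\mathbf 1_I(H)\ge\theta\mathbf 1_I(H)$ for some $\theta>0$. Then $(H-z)^{-1}$ maps $(D(A),L^2)_{1/2,1}$ to its dual, uniformly for $\operatorname{Re}z\in J$ and $\operatorname{Im}z\ne0$.

Fix a compact interval $J\subset(0,\infty)$ with $\operatorname{supp}\psi_0$ in its interior. Define $f(r)$ by $f'=r\zeta(r/\Lambda)^2$, so that $\operatorname{Hess}f\ge\zeta(r/\Lambda)^2g/2$.

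*Large $\lambda$.* We use the usual escape function [GM], in the unscaled metric. Let $\chi\ge0$ be compactly supported and equal to $1$ on $r\le2R_0$. By (H3) and convexity at infinity, the function

$$b_0(x,\xi)=-\int_0^\infty\chi(\exp_x2t\xi)\,dt$$

is smooth and bounded for $|\xi|^2$ near $J$, and $\{|\xi|^2,b_0\}=\chi$. Cut it off in energy and at a large radius $R$, obtaining $b$. The spatial cutoff produces an error $O(1/R)$ in a region where $\operatorname{Hess}f\ge g/2$. Hence

$$4\operatorname{Hess}f(\xi,\xi)+\{|\xi|^2,b\}\gtrsim1\qquad\text{for }|\xi|^2\text{ near }J.$$

Gårding's inequality gives a uniform strict Mourre estimate for $A=-i\mathcal T_f+\lambda\operatorname{Op}_{1/\lambda}(b)$ when $\lambda>\lambda_0$.

*Frequencies $\lambda\le\lambda_0$.* In the spirit of [BR], take $A=-i\mathcal T_f$. By (3.1) and one integration by parts,

$$\langle[P,iA]u,u\rangle\ge2E\|u\|^2-2\|(P-E)u\|\,\|u\|-C\|\tilde r^{-1}u\|^2.$$

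Lemma 5 gives a uniform strict Mourre estimate near each $E\in J$.

In both cases, $\nabla f$ is complete with bounded derivative, $e^{itA}$ preserves $H^1$, and the first two commutators of $P$ with $A$ are uniformly bounded $H^1\to H^{-1}$. We may therefore apply Mourre's theorem to the direct sum over all $\lambda\in2^{\mathbb Z}$. This makes its conclusion uniform in $\lambda$.

The operator $A(P+1)^{-1}\tilde r^{-1}$ is uniformly bounded. By real interpolation, $(P+1)^{-1}$ maps the space with norm $\sum_kR_k^{1/2}\|u\|_{L^2(\tilde r\asymp R_k)}$ into $(D(A),L^2)_{1/2,1}$. That norm is dominated by the spatial norm of $Z'$. Now use

$$(P-z)^{-1}=(P+1)^{-1}+(z+1)(P+1)^{-2}+(z+1)^2(P+1)^{-1}(P-z)^{-1}(P+1)^{-1}.$$

By (2.2), $\psi_0(P)$ is bounded on the weighted spaces. So $\psi_0(P)(P-z)^{-1}$ is bounded between the spatial parts of $Z'$ and $Z$ for $\operatorname{Re}z\in J$. For other $z$ this follows from the spectral theorem. Plancherel's theorem in time gives $G:Z'\to Z$, and likewise for the advanced propagator. The remaining assertions follow by $TT^*$. ∎

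## 4. Nearly radial geodesics

Let $y$ lie in the end, with $\rho(y)=s$. For a unit speed geodesic $\gamma(\tau)$ from $y$, let $\vartheta(\tau)$ be its angle with $\nabla\rho$, and put $\vartheta_0=\vartheta(0)$. Define its *excess* by $\mathcal E=\tau-(\rho(\gamma(\tau))-s)$.

**Lemma 6.** *There is $\mu_0>0$, independent of $y$, such that $\exp_y$ is a diffeomorphism from the open cone $\{\vartheta_0<2\mu_0\}$ onto its image. On this image, $d=|\exp_y^{-1}(\cdot)|$ satisfies*

$$|\nabla d-\nabla\rho|\lesssim(s/\rho)^{c_0},\qquad|d-\rho|\lesssim s,\qquad\frac{c_1}{s+d}\le\operatorname{Hess}d|_{(\nabla d)^\perp}\le\frac Cd.$$

*Proof.* We have $\dot\rho=\cos\vartheta$ and $(\cos\vartheta)^{\cdot}=\operatorname{Hess}\rho(\dot\gamma,\dot\gamma)$. For $\vartheta_0\le1$ this gives

$$(s/\rho)^C\sin\vartheta_0\le\sin\vartheta\le(s/\rho)^{c_0}\sin\vartheta_0.$$

Since $2c_0>1$, it follows that $\mathcal E=\int(1-\cos\vartheta)\,d\tau\lesssim s\vartheta_0^2$. For fixed $\eta>0$, moreover,

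$$\mathcal E\asymp s\vartheta_0^2\qquad\text{when }\rho\ge(1+\eta)s.\tag{4.1}$$

*The Hessian.* Suppose $\vartheta_0\le\mu_1$, with $\mu_1$ to be chosen. Let $A_d$ be the shape operator of the spheres about $y$ along $\gamma$. It solves $A_d'+A_d^2+\mathrm{Rm}(\cdot,\dot\gamma)\dot\gamma=0$, so $A_d\le C/\tau$ as long as it exists.

If $\vartheta_0=0$, Riccati comparison gives $A_d\ge\operatorname{Hess}\rho\ge c_0/(s+\tau)$. Fix a large $K$. By comparison and continuous dependence, $A_d>c_1/(s+\tau)$ for $\tau\le Ks$, if $\mu_1$ is small in terms of $K$.

Suppose this inequality holds on $(0,\tau_1)$, where $\tau_1\ge Ks$. Let $\beta$ be the ray with $\beta(\tau_1)=\gamma(\tau_1)$. Along it, $A_\rho=\operatorname{Hess}\rho\ge c_0/(s+\tau)$ on $[\tau_1/K,\tau_1]$. On this interval the two geodesics are $O_K(\mu_1)$-close at scale $\tau_1$. In corresponding parallel frames, $D=A_d-A_\rho$ therefore satisfies

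$$D'+A_dD+DA_\rho=O_K(\mu_1\tau_1^{-2}).$$

Since $|D(\tau_1/K)|\lesssim K/\tau_1$, integration gives

$$\tau_1|D(\tau_1)|\le CK^{1-2c_1}+C_K\mu_1 .$$

Choose $K$ large and then $\mu_1$ small. Then $A_d(\tau_1)>c_1/(s+\tau_1)$, so the inequality holds for all time. In particular there are no conjugate points for $\vartheta_0\le\mu_1$.

*Injectivity.* Fix $\eta$ with $2\eta s<\operatorname{inj}(y)$. Let $x=\exp_yv$ with $\vartheta_0(v)<2\mu_0$. If $\rho(x)\le(1+\eta)s$, then $|v|<\operatorname{inj}(y)$, so $v$ is unique.

Otherwise, move $x$ inward along its ray to the level $(1+\eta)s$, and lift this path through $\exp_y$ starting from $v$. While the lift has $\vartheta_0<\mu_1$, the first variation formula and (4.1) give

$$|d\mathcal E/d\rho|=1-\cos\vartheta\lesssim(\mathcal E/s)(s/\rho)^{2c_0}.$$

By Gronwall's inequality and (4.1), $\vartheta_0\le C\mu_0$ along the lift. Choose $C\mu_0<\mu_1/2$. The lift then exists throughout and ends within the injectivity radius. Any two such lifts have the same endpoint, so they coincide. ∎

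## 5. The outgoing parametrix

Call an operator of scale $R_k$ *outgoing* if, on its microsupport, $|\xi|\asymp1$ and $\xi$ makes an angle at most $\mu_0/2$ with $\nabla\rho$. Here $k\ge k_0$, with $k_0$ fixed so that these operators are supported well inside $\{r>2\Lambda\}$.

**Proposition 7.** *Let $B_k$ and $C_k$ be uniform families of operators of scale $R_k$, with $B_k$ outgoing and only finitely many $B_k$ nonzero. For $F\in S'$ with compact time support there are $v$ and $F_{\rm err}$ such that*

$$(\partial_t+iP)v=\sum_kB_kC_kF+F_{\rm err},\qquad\|v\|_{S\cap Z\cap L^\infty L^2}+\|F_{\rm err}\|_{Z'}\lesssim\|F\|_{S'}.$$

*The constant does not depend on the number of terms.*

We construct the parametrix here and estimate it in Section 6. Fix $k$, and put $s=R_k$, $B=B_k$ and $t_0=\eta s$.

On $[0,t_0]$, let $W(t)$ be the local WKB parametrix with $W(0)=B$. Its error $E=(\partial_t+iP)W$ is $O(s^{-\infty})$. Let $d=d(x,y)$ be the function in Lemma 6, and put $\Phi=d^2/4t$. By stationary phase, after an $O(s^{-\infty})$ modification of $W$,

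$$W(t_0,x,y)=t_0^{-n/2}e^{i\Phi}b(x,y),\qquad|\nabla_x^jb|\lesssim s^{-j}.$$

Here $b$ is supported at points $x=\exp_y(2t_0\xi)$ with $|\xi|\asymp1$ and $\angle(\xi,\nabla\rho)\le\mu_0$.

For $t\ge t_0$, treat $y$ as a parameter. Put $X=\nabla(d^2/2)$ and $H=\nabla X$. Let $\alpha^{-2}$ be the Jacobian of $\exp_y$ with respect to $\mu$, so that

$$X\log\alpha=\tfrac12(n-\operatorname{tr}H-X\log w).\tag{5.1}$$

Solve the transport equations

$$(t\partial_t+X)b_0=0,\qquad(t\partial_t+X)b_{j+1}=it\,\alpha^{-1}\Delta_w(\alpha b_j),\tag{5.2}$$

with $b_0(t_0)=b/\alpha$ and $b_j(t_0)=0$ for $j\ge1$. For a large fixed $N$, set

$$W=t^{-n/2}e^{i\Phi}\alpha\sum_{j=0}^Nb_j.$$

Since $\Phi_t+|\nabla\Phi|^2=0$, its error is

$$E=-it^{-n/2}e^{i\Phi}\Delta_w(\alpha b_N).\tag{5.3}$$

The support moves along the characteristics $x=\exp_y(2t\xi)$, so $d\asymp t\asymp\rho(x)$ on it. Let $\mathfrak a$ equal $t^{-n/2}\alpha$ on this support and zero elsewhere. By change of variables, and by (5.1) with Lemma 6,

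$$\int\mathfrak a^2\,d\mu(x)\lesssim1,\qquad\mathfrak a\lesssim s^{-n/2}(t/s)^{-(1+(n-1)c)/2}.\tag{5.4}$$

**Lemma 8.** *Put $\ell=s^{1-c}d^c$. On the support of $W$, for $t\ge t_0$ and $i,l\ge0$,*

$$|\nabla^lH|\lesssim\ell^{-l},\qquad|\nabla^{l+1}\log\alpha|\lesssim\ell^{-l-1},\qquad|\nabla^l(t\partial_t)^ib_j|\lesssim s^{-j}\ell^{-l}.\tag{5.5}$$

*Along rays, with $a=e^{-i\Phi}W$,*

$$|\partial_\rho^l(d-\rho)|\lesssim s\,t^{-l},\qquad|\partial_t^i\partial_\rho^la|\lesssim t^{-i-l}\mathfrak a.\tag{5.6}$$

*Proof.* Lemma 6 gives $c_1-O(s/d)\le H\le C$. All the bounds hold at $t=t_0$ by bounded geometry. We repeatedly use the following consequence of Gronwall's inequality along characteristics. If

$$(t\partial_t+X)|\tau|\le-\big(\theta-O(s/d)\big)|\tau|+C\ell^{-l}\quad\text{with }\theta>lc,$$

and $|\tau|\lesssim s^{-l}$ initially, then $|\tau|\lesssim\ell^{-l}$.

Differentiating $\nabla_XX=X$ gives $\nabla_XH+H^2-H=-\mathrm{Rm}(\cdot,X)X$. Differentiate $l\ge1$ more times. By induction and (H1),

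$$\nabla_X\nabla^lH+\sum_{i=1}^{l+2}H_{(i)}\nabla^lH-\nabla^lH=O(\ell^{-l}),$$

where $H_{(i)}$ denotes $H$ acting on the $i$th index. The damping rate is $\theta=(l+2)c_1-1$, which exceeds $lc$ because $c_1>c>1/2$. This proves the bound for $H$.

Differentiating (5.1) or (5.2) $l\ge1$ times gives the damping rate $lc_1>lc$, and the remaining terms are controlled by induction. The source in the equation for $b_{j+1}$ is

$$O(s^{-j}t\ell^{-2})=O\big(s^{-j-1}(t/s)^{1-2c}\big).$$

This is integrable against $dt/t$, which also gives the case $l=0$. Finally, $t\partial_t$ commutes with $t\partial_t+X$. This proves (5.5).

Let $\mathcal A$ be the tensor algebra, closed under contractions, generated by:

- $\ell^l\nabla^lH$, $\ell^{l+1}\nabla^{l+1}\log\alpha$ and $s^j\ell^l\nabla^l(t\partial_t)^ib_j$;
- $g$, $\nabla d$, $d^{2+l}\nabla^l\mathrm{Rm}$ and $d^l\nabla^l\log w$;
- $(d/t)^{\pm1}$ and the nonnegative powers of $s/d$.

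Its elements are bounded. It is stable under $\ell\nabla$ and $t\partial_t$. By the differentiated equations above, it is also stable under $\nabla_X$.

Along a ray, put $z=\partial_\rho-\nabla d$ and $\tilde z=(d/s)^cz$. Then $\tilde z$ is bounded, and

$$d\,\nabla_{\partial_\rho}=\nabla_X+(s/d)^{2c-1}\ell\,\nabla_{\tilde z},\qquad d\,\nabla_{\partial_\rho}z=-(H-\nabla d\otimes\nabla d)z,\qquad\partial_\rho d=1-\tfrac12|z|^2.$$

So polynomials in $\tilde z$ with coefficients in $\mathcal A$ are stable under $d\,\nabla_{\partial_\rho}$. This proves (5.6), since $(s/d)^{2c}\lesssim s/d$. ∎

## 6. Proof of Proposition 7

Take a smooth partition $1=\sum_{m\ge0}\beta_m(t)$ on $[0,\infty)$. Here $\beta_0$ is supported in $t\lesssim s$, and $\beta_m$ is supported in $t\asymp2^ms$ for $m\ge1$. Write

$$Q=2^m,\qquad T=Qs,\qquad K=\beta_mW,\qquad K*F(t)=\int_{t'<t}K(t-t')F(t')\,dt'.$$

The kernel $K$ is supported where $r(y)\asymp s$ and $r(x)\asymp T$. For large $m$, (5.4) reads

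$$\mathfrak a\lesssim\mathfrak a_0:=(sT)^{-n/4}Q^{-1/4-\sigma},\qquad\sigma=\tfrac14(n-1)(2c-1)>0.\tag{6.1}$$

Since $q'\le2\le q$, in estimating $K*F$ we may assume that $F$ is supported in a time interval of length $T$.

### Step 1. The error

By (5.3) and (5.5), the amplitude of $\beta_mE$ and its $t\partial_t$ derivative are $O(s^{-N}T^{-2c}\mathfrak a)$ for $t\ge t_0$. Also $\Phi_{tt}\asymp1/T$. By van der Corput's lemma, the Fourier transform of $\beta_mE$ in $t$ has $L^2_x$ norm $O(s^{-N}T^{1/2-2c})$, uniformly in $y$ and in the time frequency. The $L^2_{t,x}$ norm of $\beta_mE$ has the same bound.

These two facts bound convolution with $\beta_mE$ from $L^2L^2$ and from $L^1L^2$ into $L^2L^2$, at the cost of a factor $s^{n/2}$ from the $y$ integration. Interpolating, and using $C_k:L^{p'}\to L^2$, we get

$$\|(\beta_mE)*C_kF\|_{L^2L^2}\lesssim s^{-1}T^{1/2-2c}\|F\|_{S'}.\tag{6.2}$$

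### Step 2. Orthogonality

We claim that

$$\|K*F(t)\|_2\lesssim\min\big(\|F\|_{S'},\ s^{1/2}\|F\|_{L^2L^2}\big).\tag{6.3}$$

Duhamel's formula and $2c>1$ give $\|W(t)-U(t)B\|_{L^1\to L^2}\lesssim s^{-N}$ for all $t\ge0$. If $F$ is supported in a time interval of length $s$, then (6.3) follows from the dual of (2.4) and from unitarity. This also proves (6.3) for bounded $m$.

For large $m$, consider two sources $(t_1',y_1)$ and $(t_2',y_2)$ with $D=|t_1'-t_2'|\ge C's$, where $C'$ is large. Write $K_i=K(t-t_i',x,y_i)$, and similarly $\mathfrak a_i$. By (5.6), along a ray the difference $\Psi$ of the two phases satisfies

$$|\partial_\rho\Psi|\asymp D/T,\qquad|\partial_\rho^l\Psi|\lesssim DT^{-l}.$$

If $\chi$ is a cutoff adapted to a $\rho$-interval of length $b\lesssim T$, integration by parts gives, for every $N'$,

$$\Big|\int\chi K_1\overline{K_2}\,d\rho\Big|\lesssim(1+bD/T)^{-N'}\int_{\operatorname{supp}\chi}\mathfrak a_1\mathfrak a_2\,d\rho.\tag{6.4}$$

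On $\rho\asymp T$, the measure $\mu$ is comparable to a product measure $d\rho\,d\omega$. Split $F$ into time intervals of length $s$, and expand the squared $L^2$ norm using this product measure. Pairs of intervals at distance $O(s)$ are controlled by the case already proved. By (6.4) with $b\asymp T$, and by (5.4), the remaining pairs contribute at most a constant times

$$\iint_{|t_1'-t_2'|\ge s}|t_1'-t_2'|^{-N'}\|F(t_1')\|_1\|F(t_2')\|_1\,dt_1'\,dt_2'.$$

The source region has volume $O(s^n)$. For large $N'$, Young's and Hölder's inequalities complete the proof of (6.3).

### Step 3. A uniform bound

The function $u=K*C_kF$ solves

$$(\partial_t+iP)u=\delta_{m0}BC_kF+(\beta_m'W+\beta_mE)*C_kF.$$

By (6.2) and (6.3), the last term has $L^2L^2$ norm $O(T^{-1/2}\|F\|_{S'})$, and $\|u\|_{L^2L^2}\lesssim T^{1/2}\|F\|_{S'}$. By (5.5) and nonstationary phase, $K=B'K+O(T^{-\infty})$ for a suitable operator $B'$ of scale $T$. So (2.4) gives

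$$\|K*C_kF\|_S\lesssim\|F\|_{S'}.\tag{6.5}$$

We next improve this, for large $m$ and some $\delta>0$, to

$$\|K*C_kF\|_S\lesssim Q^{-\delta}\|F\|_{S'}.\tag{6.6}$$

### Step 4. The gain when $n=2$

Interpolate (6.3) with $\|K*F(t)\|_\infty\lesssim\mathfrak a_0\|F\|_{L^1L^1}$, and integrate over a time interval of length $O(T)$. This gives

$$\|K*F\|_{L^4L^4}\lesssim(sT)^{1/4}\mathfrak a_0^{1/2}\|F\|_{L^{4/3}L^{4/3}}\lesssim Q^{-1/8}\|F\|_{L^{4/3}L^{4/3}}.$$

Estimate (6.5) holds for every admissible pair with $q<\infty$. Interpolation therefore proves (6.6) for all of them.

### Step 5. The gain at the endpoint

We use the refined decoupling theorem [GIOW, Theorem 4.2], a consequence of [BD], in the following planar form. Let $f=\sum f_\tau$ be a sum of wave packets for a compact arc of the parabola, with comparable $L^6$ norms. Their tubes have size $L^{1/2+\delta}\times L$ and lie in a disc of radius $O(L)$. Let $\Omega$ be a union of $L^{1/2}$-squares, each meeting at most $m_0$ tubes. Then, for $\delta\ll\varepsilon$,

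$$\|f\|_{L^6(\Omega)}^6\lesssim_\varepsilon L^\varepsilon m_0^2\sum\|f_\tau\|_6^6.\tag{6.7}$$

For functions on $\mathbb R$, put $[f]=\sup_{|I|=L^{1/2}}\big(|I|^{-1}\int_I|f|^2\big)^{1/2}$.

**Lemma 9.** *Let $V(t)=e^{it\partial_\rho^2}V_0$, with $\widehat V_0$ supported in a fixed compact set. If $[V(t)]\le\mathfrak m$ for $|t|\le L$, then*

$$\int_{|t|\le L}\int|V|^6\lesssim_\varepsilon L^{1+\varepsilon}\mathfrak m^4\|V_0\|_2^2.$$

*Proof.* Normalize $\mathfrak m=1$. Expand $V_0=\sum c_\tau\varphi_\tau$ in a tight frame of wave packets of width $L^{1/2}$. The evolved packets have heights $a_\tau=L^{-1/4}|c_\tau|$.

For every $t$ we have $c_\tau=\langle V(t),e^{it\partial^2}\varphi_\tau\rangle$. Bessel's inequality and the rapid decay of the packets therefore give $\sum a_\tau^2\lesssim L^{2\delta}$, where the sum is over tubes meeting any given $L^{1/2}$-square in $|t|\le L$.

The packets with $a_\tau\le L^{-1}$ have a bounded sum, so the $L^2$ bound suffices for them. Divide the others into $O(\log L)$ classes with $a_\tau\asymp a$. In each class we may take $m_0\lesssim L^{2\delta}a^{-2}$. Apply (6.7) on squares of side $L$ and sum. The result is at most a constant times

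$$L^{\varepsilon+4\delta}\sum a_\tau^2L^{3/2}\lesssim L^{1+\varepsilon+4\delta}\|V_0\|_2^2.\qquad∎$$

Now let $n\ge3$, so that $q=2$ and $p=2n/(n-2)\le6$. Put $u=K*F$ and

$$L=Q^{1-\varepsilon},\qquad\mathfrak m=\mathfrak a_0T^{1/2}L^{-1/4}\|F\|_{L^2L^1}.$$

Fix a ray, and let $v(t,\rho)$ be the restriction of $u$ to it, extended by zero. Put $v_j=(\partial_t-i\partial_\rho^2)^jv$.

By (5.6), $\Phi_t+\Phi_\rho^2=O(1/Q)$, and each derivative in $t$ or $\rho$ gains $1/T$. Hence $Q^jv_j$ is given by a kernel with the same phase as $K$ and an amplitude obeying (5.6). Cauchy–Schwarz gives the first bound below. For the second, use (6.4) with $b=L^{1/2}$ and Schur's test, noting that $s\le T/b$:

$$\|v_j\|_\infty\lesssim Q^{-j}L^{1/4}\mathfrak m,\qquad[v_j(t)]\lesssim Q^{-j}\mathfrak m.\tag{6.8}$$

Let $\Pi$ be a smooth, compactly supported Fourier multiplier in $\rho$, equal to $1$ near the range of $\Phi_\rho$. Nonstationary phase gives $\|(1-\Pi)v\|_\infty\lesssim\mathfrak m$. Define the free solutions

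$$V_{t_1}(t)=e^{i(t-t_1)\partial_\rho^2}\Pi v(t_1).$$

For $|t|\le L$, the operator $e^{it\partial^2}\Pi$ has norm $O(L)$ on $L^\infty$. Taylor's formula in $t_1$, to an order $N_1\ge2/\varepsilon$, therefore gives

$$V_{t_1}(t)=\sum_{j<N_1}\frac{(t_1-t)^j}{j!}\Pi v_j(t)+O_{L^\infty}(\mathfrak m),\qquad|t-t_1|\le L.\tag{6.9}$$

In particular $[V_{t_1}(t)]\lesssim\mathfrak m$ there.

Choose $\chi\in C_c^\infty(-1,1)$ with integral $1$ and vanishing moments of orders $1,\dots,N_1$. Set

$$v^\flat(t)=L^{-1}\int\chi\big((t-t_1)/L\big)V_{t_1}(t)\,dt_1.$$

Then $\|v^\flat\|_2\lesssim\|v\|_2$, and (6.9) gives $\|v-v^\flat\|_\infty\lesssim\mathfrak m$. Hence $\|v-v^\flat\|_6^6\lesssim\mathfrak m^4\|v\|_2^2$. Hölder's inequality in $t_1$ and Lemma 9 give $\|v^\flat\|_6^6\lesssim L^\varepsilon\mathfrak m^4\|v\|_2^2$. Integrating over the rays, we obtain

$$\|u\|_{L^6_{t,x}}^6\lesssim Q^\varepsilon\mathfrak m^4\|u\|_{L^2_{t,x}}^2.$$

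Combine this with (6.3), (6.8) and Hölder's inequality. For $2<b<\infty$,

$$\|u\|_{L^b_{t,x}}\lesssim Q^{\varepsilon+\frac14(1-6/b)_+}\Big(\mathfrak a_0T^{1/2}L^{-1/4}\|F\|_{L^2L^1}\Big)^{1-2/b}\Big((sT)^{1/2}\|F\|_{L^2L^2}\Big)^{2/b}.$$

Thus the linear map $F\mapsto u$ is bounded from $(L^2L^2,L^2L^1)_{1-2/b,1}$ to $L^b_{t,x}$. Take two values of $b$ within $\varepsilon$ of $p$, one on each side, and apply the reiteration theorem [BL]. We have

$$L^2L^{p'}\subset L^2L^{p',2}=(L^2L^2,L^2L^1)_{1-2/p,2},\qquad L^{p,2}\subset L^p.$$

Finally use Hölder's inequality in time, $1-2/p=2/n$, and (6.1):

$$\|u\|_{L^2L^p}\lesssim Q^{O(\varepsilon)}\big(\mathfrak a_0TQ^{-1/4}\big)^{2/n}(sT)^{\frac{n-2}{2n}}\|F\|_{L^2L^{p'}}=Q^{O(\varepsilon)-2\sigma/n}\|F\|_{L^2L^{p'}}.$$

For small $\varepsilon$ this proves (6.6).

### Step 6. Summation

Restore the index $k$, and put

$$v=\sum_{k,m}(\beta_mW_k)*C_kF,\qquad F_{\rm err}=\sum_{k,m}(\beta_mE_k)*C_kF.$$

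For fixed $m$, both the source regions and the target regions have bounded overlap in $k$. Since $p,q\ge2$, we can sum (6.5) and (6.6) in $\ell^2$ over $k$, and then sum over $m$. This bounds $\|v\|_S$.

By (6.3), the $(k,m)$ term of $v$ has $Z$ norm $O(2^{-\epsilon_0(k+m)}\|F\|_{S'})$. By (6.2), the $(k,m)$ term of $F_{\rm err}$ has $Z'$ norm $O(T^{-\epsilon_0}\|F\|_{S'})$. Both bounds are summable. The energy identity then gives

$$\|v\|_{L^\infty L^2}^2\lesssim\|F\|_{S'}\|v\|_S+\|F_{\rm err}\|_{Z'}\|v\|_Z\lesssim\|F\|_{S'}^2.\qquad∎$$

## 7. Proof of Theorem 1

Choose $\psi\in C_c^\infty(0,\infty)$ equal to $1$ on $\operatorname{supp}\psi_0$. Suppose that $u=\psi(P)u$ and $(\partial_t+iP)u=F_1+F_2$ on a compact time interval. We claim that, uniformly in the interval,

$$\|u\|_S\lesssim\mathcal N:=\|u\|_{L^\infty L^2}+\|u\|_Z+\|F_1\|_{S'}+\|F_2\|_{Z'}.\tag{7.1}$$

If $\mathcal N$ is finite, then so is the left side, by (2.2).

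Let $\nu=\langle dr,\xi\rangle/|\xi|$. Fix $\delta$ small in terms of $\mu_0$, and take $\epsilon_1\ll\delta$ in (2.1). This is possible because $\mu_0$ does not depend on $r$. A microlocal partition gives

$$\psi(P)=\sum_k\Big(B_k^0+(B_k^+C_k)^*+(B_k^-C_k)^*\Big)+\text{negligible},$$

where all operators in the $k$th term have scale $R_k$. For $k<k_0$ we take $B_k^\pm=0$. For $k\ge k_0$, the operator $B_k^0$ is microsupported in $|\nu|\le1-3\delta$, and $B_k^\pm$ in $\pm\nu\ge1-4\delta$. Thus $B_k^+$ and the complex conjugate of $B_k^-$ are outgoing.

The negligible term contributes $O(\mathcal N)$ to $\|u\|_S$. So do the terms with $k<k_0$, by (2.4).

*The radial terms.* Given $F\in S'$, take $v$ from Proposition 7 and pair its equation with $u$. Integration by parts gives

$$\Big|\int\Big\langle u,\sum_kB_k^+C_kF\Big\rangle dt\Big|\lesssim\mathcal N\|F\|_{S'}$$

for every finite sum. By duality, the $+$ terms contribute $O(\mathcal N)$. Complex conjugation and time reversal treat the $-$ terms.

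*The nonradial terms.* By (2.1), for $|\xi|\asymp1$ and $|\nu|\le1-\delta$,

$$\{|\xi|^2,\nu\}=2|\xi|^{-1}\operatorname{Hess}r(\xi,\xi)\asymp1/r.$$

Choose $m$ with $m'=m_1^2$, where $m_1=1$ on $|\nu|\le1-2\delta$ and $m_1$ is supported in $|\nu|\le1-\delta$. Let $\psi_1\in C_c^\infty(0,\infty)$ equal $1$ near $\operatorname{supp}\psi$. Using a dyadic partition, quantize the symbols

$$m(\nu)\psi_1(|\xi|^2)^2\zeta(r/\Lambda)^2\qquad\text{and}\qquad m_1(\nu)\psi_1(|\xi|^2)\zeta(r/\Lambda)\{|\xi|^2,\nu\}^{1/2}$$

to a symmetric operator $A_0$ and an operator $A_1$, respectively. The operator $A_0$ is bounded on $L^2$, $S$ and $Z$. The symbolic calculus gives

$$\langle i[P,A_0]u,u\rangle=\|A_1u\|^2+O\big(\|\tilde r^{-1}u\|^2+\Lambda^{-1}\|u\|^2_{L^2(r\lesssim\Lambda)}\big).$$

The time integral of the remainder is $O(\|u\|_Z^2)$. Integrating $\frac d{dt}\langle A_0u,u\rangle$ therefore yields

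$$\|A_1u\|^2_{L^2L^2}\lesssim\mathcal N^2+\mathcal N\|u\|_S.$$

For $k\ge k_0$, the operator $R_k^{1/2}A_1$ is elliptic on the microsupport of $B_k^0$. Hence

$$\sum_{k\ge k_0}\Big(R_k^{-1}\|B_k^0u\|^2_{L^2L^2}+R_k\|[P,B_k^0]u\|^2_{L^2L^2}\Big)\lesssim\|A_1u\|^2_{L^2L^2}+\|u\|_Z^2.$$

Apply (2.4) to $v=B_k^0u$, with $B$ microlocally the identity on the microsupport of $B_k^0$, and sum the squares. Together with the other terms, this gives $\|u\|_S^2\lesssim\mathcal N^2+\mathcal N\|u\|_S$, which proves (7.1).

Proposition 4 and (7.1) now give the homogeneous estimate in (2.3). They also give $G:Z'\to S$, and the same bound for the advanced propagator. By duality, $G:S'\to Z\cap L^\infty L^2$. A final application of (7.1) gives $G:S'\to S$. This proves (2.3), and hence Theorem 1. ∎

## 8. Proof of Corollary 2

**(a)** Hypothesis (H1) is immediate. To check (H2), parametrize the outward normal geodesics from a large level set $\{r_0=R\}$ by arclength $\rho\ge R$. Since $\operatorname{Hess}_g(r_0^2/2)=(1+O(\varepsilon))g$, along them

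$$r_0=(1+O(\varepsilon))\rho,\qquad\dot r_0=1+O(\varepsilon).$$

They therefore make an angle $O(\sqrt\varepsilon)$ with $\partial_{r_0}$. The curvature tensor of a cone annihilates $\partial_{r_0}$, so the radial curvatures along these geodesics are $O(\sqrt\varepsilon\rho^{-2})$. The initial shape operator is $(1+O(\varepsilon))/R$. Riccati comparison keeps it above $3/(4\rho)$.

The normal exponential map onto $\{r_0\ge R\}$ is thus a proper local diffeomorphism, hence a covering. It has one sheet over the boundary, so it is a diffeomorphism. This proves (H2).

**(b)** Choose $c_0\in(1/2,1)$ with $c_0(1-c_0)\ge\kappa$. By Riccati comparison, the shape operators of the spheres about $o$ are at least $c_0/t$. So $o$ has no conjugate points, and $\exp_o$ is a covering, hence a diffeomorphism. Thus (H2) holds with $\rho=\operatorname{dist}(o,\cdot)$. Since $\rho^2$ is uniformly convex, (H3) holds too.

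**(c)** By the Gaussian bound, the Green operator $\mathcal G$ of $-\Delta_g$ has kernel $O(\operatorname{dist}^{2-n})$. Hence $\mathcal GV$ is compact on $C_0(M)$, and $\mathcal G(V1)\in C_0(M)$. By hypothesis, $I+\mathcal GV$ is injective on $C_0(M)$. The Fredholm alternative gives a real function $\varphi$ with $(-\Delta_g+V)\varphi=0$ and $\varphi\to1$ at infinity.

The negative part of $\varphi$ is compactly supported and has zero energy. Since the operator is nonnegative, this negative part is itself a null solution, so it vanishes. The strong maximum principle gives $\varphi>0$, and hence $\varphi\asymp1$. Scaled elliptic estimates give $|\nabla^k\varphi|\lesssim\langle x\rangle^{-k}$. Finally,

$$\varphi^{-1}(-\Delta_g+V)\varphi=-\Delta_w,\qquad w=\varphi^2,$$

so Theorem 1 applies. ∎

## 9. Proof of Theorem 3

We build an infinite self-similar chain of perfect lenses. Fix $1/4<\kappa'<\kappa$.

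**The profile.** There are $D>2$ and a smooth function $j$ on $[1,D]$, positive in the interior, such that

$$j=x-1\ \text{ near }1,\qquad j=D-x\ \text{ near }D,\qquad-j''/j\le\kappa'/x^2.$$

To construct it, recall that $j''+\kappa'x^{-2}j=0$ is oscillatory because $\kappa'>1/4$. So we can choose $k\in C_c^\infty(2,\infty)$, with $0\le k\le\kappa'/x^2$, such that every solution of $j''+kj=0$ has a zero in $\operatorname{supp}k$.

Take $j$ convex on $[1,2]$, equal to $x-1$ near $1$, and affine with large slope near $2$. Continue it by $j''+kj=0$. If that slope is large enough, the slope at the first zero is below $-2$. Cut off $k$ just before this zero, so that $j$ becomes affine with slope below $-1$ while still positive. Then bend $j$ convexly until its slope is $-1$, and continue it affinely to its zero $D$.

**One lens.** The metric $dx^2+j(x)^2g_{S^{n-1}}$ is a smooth metric on $S^n$, flat near both poles. All geodesics from one pole reach the other at time $D-1$, and the induced map of directions is an isometry.

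Write this metric as $g_1$ in Fermi coordinates $(x_1,y)$ along a meridian. Then $g_1-g_{\rm eucl}=O(|y|^2)$, and this difference vanishes for $x_1$ near $1$ or $D$. For small $\theta>0$, put

$$\gamma=\chi_\theta(y)(g_1-g_{\rm eucl}),\qquad\chi_\theta(y)=\zeta(\log|y|/\log\theta).$$

The cutoff equals $1$ for $|y|\le\theta^2$ and vanishes for $|y|\ge\theta$. For $l\ge1$ it satisfies $|\partial^l\chi_\theta|\lesssim|y|^{-l}/|\log\theta|$. As $\theta\to0$, therefore, $\gamma\to0$ in $C^1$, and uniformly

$$\mathrm{Rm}(g_{\rm eucl}+\gamma)=\chi_\theta\,\mathrm{Rm}(g_1)|_{y=0}+o(1).\tag{9.1}$$

**The metric.** Define

$$g_{ab}(x)=\delta_{ab}+\sum_{m\ge0}\gamma_{ab}(D^{-m}x),\qquad o=0.$$

The summands have disjoint supports, and (H1) follows by scaling. Also $\operatorname{Hess}_g(|x|^2/2)=(1+o(1))g$, so $g$ is nontrapping for small $\theta$.

Along a unit speed geodesic from $0$, the same identity gives $|x(t)|=(1+o(1))t$ and $\dot x=x/|x|+o(1)$. Thus $\dot x=e_1+o(1)$ on the support of the curvature. On the axis of $g_1$, planes containing $e_1$ have curvature $-j''/j$. So (9.1) proves (1.2) for small $\theta$, which we now fix.

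All geodesics leaving $z_0=e_1$ in a fixed small cone about $e_1$ pass through every point $z_m=D^me_1$, at time $\tau_m=D^m-1$. Their directions there are given by an orthogonal map $O_m$. The metric is Euclidean near each $z_m$.

**Failure of the estimate.** Let $P=-\Delta_g$ and $p=2n/(n-2)$. Choose $\varphi$ with $\|\varphi\|_2=1$ and with $\widehat\varphi\in C_c^\infty(\mathbb R^n\setminus0)$ supported in that cone. Choose $\psi\in C_c^\infty(0,\infty)$ with $\psi(|\xi|)=1$ near $\operatorname{supp}\widehat\varphi$. Put

$$f_0=\psi(h\sqrt P)\big[h^{-n/2}\varphi((\cdot-z_0)/h)\big],\qquad f_m=e^{-i\tau_m\sqrt P}f_0.$$

Fix $N$ and let $h\to0$. The half-wave propagator transports Lagrangian distributions and their principal symbols along the geodesic flow [Zw]. Hence, for $m\le N$,

$$f_m=\gamma_mh^{-n/2}\varphi\big(O_m^{-1}(\cdot-z_m)/h\big)+O_{L^{p'}}(C_Nh^2),\qquad|\gamma_m|=1.$$

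The tails at infinity are controlled by finite propagation speed and (2.2). The main terms concentrate at distinct points, and each has $L^{p'}$ norm comparable to $h$. By duality, for $h\le h_N$ and any $v\in L^p$,

$$\sum_{m=1}^N|\langle v,f_m\rangle|^2\le CN^{1-2/p}h^2\|v\|_p^2,\tag{9.2}$$

with $C$ independent of $N$.

Put $a_m(t)=\langle e^{-itP}f_0,f_m\rangle$. By the spectral theorem, $a_0$ is obtained from $a_m$ by the Fourier multiplier $e^{-i\tau_m\sqrt E}\tilde\psi(h\sqrt E)$ in time, where $0\le\tilde\psi\le1$ is a cutoff equal to $1$ on $\operatorname{supp}\psi$. This multiplier has norm at most $1$ on $L^2(\mathbb R)$. By nonstationary phase, its kernel has $L^1$ norm $O(h^\infty)$ on $|t|\ge1/2$.

Since $|a_0(t)|\ge1/2$ for $|t|\le c'h^2$, we obtain

$$\|a_m\|_{L^2(-1,1)}\ge\|a_0\|_{L^2(-1/2,1/2)}-O(h^\infty)\ge c''h,$$

with $c''>0$ independent of $m$ and $N$, once $h\le h_N$. Apply (9.2) to $v=e^{-itP}f_0$ and integrate over $[-1,1]$. This gives

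$$\|e^{-itP}f_0\|_{L^2([-1,1];L^p)}\gtrsim N^{1/p},\qquad\|f_0\|_2\asymp1.$$

As $N$ is arbitrary, the endpoint estimate fails. ∎
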